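\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NDP}{\textsf{NDP}}
\newcommand{\EDP}{\textsf{EDP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\RTIME}{\mathsf{RTIME}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mset}{\mathcal{M}}
\newcommand{\vset}{\mathcal{V}}
\newcommand{\wset}{\mathcal{W}}
\newcommand{\fset}{\mathcal{F}}
\newcommand{\cset}{\mathcal{C}}
\newcommand{\event}{\mathcal{E}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\site}{\operatorname{site}}
\newcommand{\poly}{\operatorname{poly}}

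\title{Almost Polynomial NP-Hardness of Routing on Disjoint Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of Node-Disjoint Paths (\NDP) is an undirected $N$-vertex graph with a list of demand pairs, as many of which as possible must be connected by paths that share no vertex. An $O(\sqrt N)$-approximation is known. The strongest lower bounds are due to Chuzhoy, Kim and Nimavat. They proved hardness factors of $2^{\Omega(\sqrt{\log N})}$ and later $2^{\Omega(\log^{1-\epsilon}N)}$ under quasi-polynomial time assumptions, and a factor of $N^{\Omega(1/(\log\log N)^2)}$ assuming that $\NP$ has no randomized subexponential algorithms.

We show that approximating \NDP{} within $N^{\Omega(1/\log\log N)}$ is $\NP$-hard, by a deterministic Karp reduction. Thus the factor is larger than all of the above, and the only assumption is $\PP\neq\NP$. If $\NP$ has no deterministic subexponential algorithms, the factor rises to $N^{\Omega(1/\log\log\log N)}$. Both results hold on grids and on walls, which are planar and sub-cubic, and both extend to Edge-Disjoint Paths on walls.
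\end{abstract}

\section{Introduction}

This paper concerns the approximability of Node-Disjoint Paths (\NDP). An instance consists of an undirected graph on $N$ vertices and a set $\mset$ of \emph{demand pairs}. Each pair has a source and a destination, which are called its \emph{terminals}. A solution \emph{routes} some of the pairs, each by a path between its terminals, so that no vertex lies on two paths. Its value is the number of routed pairs. For a constant number of pairs the problem is solvable in polynomial time~\cite{RS}. In general, the best known approximation ratio is $O(\sqrt N)$~\cite{KS}. It improves to $\tilde O(N^{9/19})$ on planar graphs~\cite{CKL} and to $\tilde O(N^{1/4})$ on grids~\cite{CK}.

For about a decade the best hardness factor was $\Omega(\log^{1/2-\epsilon}N)$~\cite{AZ,ACGKTZ}. Chuzhoy, Kim and Nimavat~\cite{CKN17} raised it to $2^{\Omega(\sqrt{\log N})}$, assuming $\NP\not\subseteq\DTIME(n^{O(\log n)})$. Their instances are sub-cubic and planar, and have all sources on one face. In a second paper~\cite{CKN18} they dropped the last restriction and obtained the strongest bounds known so far, on grids and walls:
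\begin{itemize}
\item $2^{\Omega(\log^{1-\epsilon}N)}$ for every $\epsilon>0$, assuming $\NP\not\subseteq\RTIME(n^{\poly\log n})$; and
\item $N^{\Omega(1/(\log\log N)^2)}$, assuming $\NP\not\subseteq\RTIME(2^{n^\delta})$ for some $\delta>0$.
\end{itemize}
All these reductions take super-polynomial time. Under $\PP\ne\NP$ alone, a constant number of levels of the construction of~\cite{CKN17} rules out every constant factor, and we are not aware of a stronger bound.

In Edge-Disjoint Paths (\EDP), the paths may share vertices but not edges. This problem also has an $O(\sqrt N)$-approximation~\cite{CKS}, and the bounds of~\cite{CKN18} hold for it on walls. If each edge may be used twice, a polylogarithmic approximation becomes possible~\cite{CL}.

\paragraph{Our Results and Techniques.}
We improve the hardness factor and the complexity assumption at the same time.

\begin{theorem}\label{thm:main}
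For some constant $c>0$, it is $\NP$-hard to approximate \NDP{} within a factor $N^{c/\log\log N}$. This holds for \NDP{} on grids, for \NDP{} on walls, and for \EDP{} on walls.
\end{theorem}

The deterministic version of the subexponential assumption of~\cite{CKN18} gives more.

\begin{theorem}\label{thm:subexp}
For some constant $c>0$, a polynomial-time $N^{c/\log\log\log N}$-approximation for any of these three problems implies $\NP\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$.
\end{theorem}

As in~\cite{CKN18}, and unlike in~\cite{CKN17}, our sources do not lie on a single face. For grids this is to be expected, since instances with all sources on the boundary have a randomized $2^{O(\sqrt{\log N}\log\log N)}$-approximation~\cite{CKN18b}. We do not obtain a factor $N^{\Omega(1)}$ under $\PP\neq\NP$. Appendix~\ref{app:csp} derives such a factor from a form of the Projection Games Conjecture.

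Here is an informal outline of the proof. We pass through a verification protocol for 3SAT with $r=O(\log\log n)$ rounds, where $n$ is the number of variables. In round $j$ the prover writes down a table, and the verifier reads one entry, at a position $x_j$. The table of round $j$ may depend on $x_1,\ldots,x_{j-2}$, but not on $x_{j-1}$ or $x_j$. So only two queries are secret at any time, and the two endpoints of a path are enough to hold them.

To simulate one round, picture a wide ribbon of vertical paths in a grid. The position of a path in the ribbon encodes the verifier's coins. One endpoint of the path lies in a row determined by the query, and is displaced sideways by an amount determined by the answer. If the answers come from a table, then all endpoints in a row have the same displacement, and the ribbon reaches them by swaying as it descends. Using many different answers for the same query would force paths to cross. The next round is simulated in the same way with the \emph{other} endpoint, on a smaller scale, inside each narrow strand of the ribbon. For a gap of $g$, each round increases the size by a factor $(g\cdot n^{1/\log\log n})^{O(1)}$. We can therefore take $g=n^{1/\log\log n}$ in polynomial time.

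Several ingredients come from earlier work. Nested scales, with many copies side by side at each scale, appear in~\cite{CKN17}. The use of planar separators to break a routing into small pieces is from~\cite{CKN18}, where it is applied at a single scale, within a Cook reduction from a one-round game. Our protocol is assembled from known algebraic tools. It uses composition~\cite{AS98} by repeated substitution of powers, as in Dinur et al.~\cite{DFKRS}. Dinur, Harsha and Kindler~\cite{DHK} showed how to compose about $\log\log n$ times with errors that only add up, and we use their idea of letting one evaluation select a single member of a decoded list. The closest protocol is the $O(\log\log n)$-round interactive oracle proof of Arnon, Chiesa and Yogev~\cite{ACY}. It also takes a square root of the degree in each round, and it enforces claimed values by quotienting~\cite{BGKS}. Our contribution is the simulation of many rounds by a single routing instance, together with a protocol of the special form that this simulation needs.

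Section~\ref{sec:prelim} defines protocols and derives the main theorems from two statements. The first is proved in Section~\ref{sec:protocol}, and the second in Sections~\ref{sec:construction}--\ref{sec:no}. Two standard algebraic lemmas are proved in Appendix~\ref{app:omitted}, and the passage to \EDP{} is in Appendix~\ref{app:edp}.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{0,\ldots,k-1\}$, and logarithms are to base $2$. For even $Q$, the \emph{grid} $G^Q$ has a vertex $(y,c)$ for every row $y\in[Q]$ and column $c\in[Q]$, with the usual horizontal and vertical edges. The \emph{wall} $\hat G^Q$ is obtained by keeping the vertical edge from $(y,c)$ to $(y+1,c)$ only when $y+c$ is even, and then deleting the corners of degree $1$.

Throughout, $\F$ is a field of prime order $q$, and degree means total degree unless stated otherwise. We use the Schwartz--Zippel lemma freely. A \emph{line} in $\F^m$ is a map $\ell(\lambda)=y+\lambda y'$ with $y'\ne0$. We rely on two further results. The first is the planar separator theorem.

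\begin{theorem}[\cite{LT}]\label{thm:LT}
Let a planar graph have at most $p$ vertices, with non-negative weights of total $1$. Its vertices can be partitioned into sets $V_1,V_2,C$, so that $|C|\le\sqrt{8p}$, no edge joins $V_1$ to $V_2$, and each of $V_1,V_2$ has weight at most $2/3$.
\end{theorem}

The second is the low-degree test of Arora and Sudan~\cite{AS03}. The statement below is a weakening of the multivariate theorem of Harsha, Kumar, Saptharishi and Sudan~\cite[Section 1.2]{HKSS}.

\begin{theorem}[\cite{AS03,HKSS}]\label{thm:LDT}
There is a constant $c_0\ge1$ with the following property. Let $m\ge 2$, $D\ge1$, $0<\epsilon\le1/2$, $q\ge(D/\epsilon)^{c_0}$ and $f:\F^m\to\F$. Suppose each line $\ell$ is given a univariate polynomial $p_\ell$ of degree at most $D$, and $\Pr_{\ell,\lambda}[f(\ell(\lambda))=p_\ell(\lambda)]\ge\epsilon$. Then some polynomial of degree at most $D$ agrees with $f$ on at least an $\epsilon^{c_0}$ fraction of $\F^m$.
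\end{theorem}

\paragraph{Protocols.}
An \emph{$r$-round protocol} $\vset$ has finite non-empty sets $\Pi_1,\ldots,\Pi_{r+1}$ of coins, $X_1,\ldots,X_r$ of queries, and $A_1,\ldots,A_r$ of answers. Let $\Omega=\Pi_1\times\cdots\times\Pi_{r+1}$, with the uniform distribution. For $\omega=(\pi_1,\ldots,\pi_{r+1})$, let $\omega_j=(\pi_1,\ldots,\pi_j)$ be its $j$th prefix. The protocol specifies query maps $x_j:\Omega\to X_j$ and a set of \emph{accepted transcripts} $(\omega,a_1,\ldots,a_r)$, where $a_j\in A_j$. Taking $x_0$ to be a constant, we require:
\begin{itemize}
\item[(V1)] for $1\le j\le r-2$, the query $x_j$ is a function of $\omega_{j+2}$;
\item[(V2)] for $1\le j\le r$, the query $x_j$ is uniform on $X_j$ and independent of the pair $(\omega_j,x_{j-1})$; and
\item[(V3)] for $1\le j\le r$, $|\Pi_j|\ge2|X_j|$.
\end{itemize}
The \emph{size} of $\vset$ is $|\vset|=|\Omega|\prod_j|X_j||A_j|$. A \emph{strategy} consists of functions $f_j(\omega_j,x)\in A_j$, defined for all prefixes $\omega_j$ and all $x\in X_j$. It is \emph{perfect} if the answers $a_j=f_j(\omega_j,x_j(\omega))$ are accepted for every $\omega$.

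From a large routing we will extract something weaker than a strategy. Table entries become short lists, and the table of round $j$ is chosen by a hidden state that may be mildly correlated with later coins.

\begin{definition}
A \emph{$\Lambda$-pseudo-strategy} is a finite non-empty set $S$, an accepted transcript $(\omega(e),a_1(e),\ldots,a_r(e))$ for each $e\in S$, and partitions $\wset_1,\ldots,\wset_r$ of $S$ into \emph{classes}, where $\wset_{j+1}$ refines $\wset_j$. For every $j$ the following must hold.
\begin{itemize}
\item[(P1)] All elements of a class $W\in\wset_j$ have the same prefix $\omega_j$, denoted $\omega(W)$.
\item[(P2)] For $W\in\wset_j$ and $x\in X_j$, the list $L(W,x)=\{a_j(e)\mid e\in W,\ x_j(\omega(e))=x\}$ has at most $\Lambda$ members.
\item[(P3)] Let $\eta\geq 0$, and for each $W\in\wset_j$ let $\event_W\subseteq\Omega$ satisfy $\Pr[\event_W\mid\omega_j=\omega(W)]\le\eta$. Then
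$\sum_{W\in\wset_j}|\{e\in W\mid\omega(e)\in\event_W\}|\le\Lambda\eta|S|$.
\end{itemize}
\end{definition}

For integers $r,g\ge1$, put $\Lambda(r,g)=(128\,r2^rg)^8$. The two halves of the reduction are as follows.

\begin{theorem}\label{thm:protocol}
Given a 3SAT formula $\varphi$ on $n$ variables, with $n$ large enough, and an integer $g\ge1$, one can deterministically write down an $r$-round protocol $\vset$ in time $(n\cdot g^{\log\log n})^{O(1)}$. The same bound holds for $2^r|\vset|$. Moreover, $|\Omega|\ge\max\{n,g\}$, $|X_j|\ge\Lambda(r,g)$ for all $j$, and:
\begin{itemize}
\item if $\varphi$ is satisfiable, then $\vset$ has a perfect strategy;
\item otherwise, $\vset$ has no $\Lambda(r,g)$-pseudo-strategy.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:routing}
Given an $r$-round protocol $\vset$, one can deterministically compute, in time $\poly(2^r|\vset|)$, an integer $K$, an even integer $Q$ with $|\Omega|\le Q\le16\cdot2^r|\vset|^2$, and a set $\mset$ of demand pairs in $\hat G^Q$, such that:
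\begin{itemize}
\item if $\vset$ has a perfect strategy, then $K$ pairs can be routed by node-disjoint paths in the wall $\hat G^Q$;
\item if $|X_j|\ge\Lambda(r,g)$ for all $j$, and at least $K/g$ pairs can be routed by node-disjoint paths in the grid $G^Q$, then $\vset$ has a $\Lambda(r,g)$-pseudo-strategy.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:subexp}]
Apply the two theorems with $9g$ in place of $g$. The wall is a subgraph of the grid, and in the wall the \EDP{} optimum is at most $9$ times the \NDP{} optimum (Observation~\ref{obs:edp}). So for each of the three problems, the optimum is at least $K$ if $\varphi$ is satisfiable, and less than $K/g$ otherwise. For some constant $C$, both the running time and the number $N$ of vertices are at most $(n\cdot g^{\log\log n})^C$. Also $N\ge\max\{n,g\}$. Let $c=1/(4C)$.

For Theorem~\ref{thm:main}, take $g=\lceil n^{1/\log\log n}\rceil$. The reduction runs in polynomial time, and $n\le N\le n^{3C}$. Hence $N^{c/\log\log N}\le g$.

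For Theorem~\ref{thm:subexp}, fix $\delta>0$ and take $g=2^{\lceil n^\delta\rceil}$. For large $n$ we have $\log N\le2C\log g\log\log n$ and $\log\log\log N\ge\frac12\log\log n$. Hence $N^{c/\log\log\log N}\le g$, and the approximation algorithm decides 3SAT in time $2^{O(n^\delta\log\log n)}$. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\section{The Protocol}\label{sec:protocol}

This section proves Theorem~\ref{thm:protocol}. Let $m=\lceil\log\log n\rceil$, $H=\{0,\ldots,\lceil n^{1/m}\rceil-1\}$, $\mu=3m+3$ and $d=3\mu|H|$. We begin with two lemmas, both proved in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:arith}
Let $q>d$. For each $\xi\in\F^\mu$ one can compute, in time $\poly(n,q)$, a tuple $z(\xi)$ of $\mu+3$ points of $\F^{\mu+1}$ and a circuit for a predicate $\Psi_\xi$ on $\F^{\mu+3}$, with the following properties. Say that a polynomial $F$ \emph{passes at $\xi$} if its values on $z(\xi)$ satisfy $\Psi_\xi$. If $\varphi$ is satisfiable, then some $F$ of degree at most $d$ passes at every $\xi$. Otherwise, for every $D\ge d$, each $F$ of degree at most $D$ passes at no more than a $4D/q$ fraction of the points $\xi$.
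\end{lemma}

\begin{lemma}\label{lem:list}
There is a constant $c_1\geq 1$ with the following property. Let $k\ge2$, $\Lambda,D\ge1$, $0<\eta\le1/2$ and $q\ge(D\Lambda/\eta)^{c_1}$. For each $x\in\F^k$, let $\Theta(x)\subseteq\F$ have size at most $\Lambda$. Then there is a set $\fset$ of at most $(\Lambda/\eta)^{c_1}$ polynomials of degree at most $D$ for which at most an $\eta$ fraction of the lines are exceptional. Here $\ell$ is \emph{exceptional} if some univariate $p\notin\{F\circ\ell\mid F\in\fset\}$ of degree at most $D$ has $p(\lambda)\in\Theta(\ell(\lambda))$ for at least $\eta q$ values of $\lambda$.
\end{lemma}

\paragraph{Parameters.}
In round $j$ the honest prover uses a polynomial $F_j$ in $m_j$ variables, and the verifier wants to know its values at $\kappa_j$ points. We set $m_1=\mu+1$ and $\kappa_1=\mu+3$, and $m_j=4$ and $\kappa_j=1$ for $j\ge2$.

Let $r$ be the least integer with $16\cdot2^{2^{r-1}}>\kappa_1d$. For large $n$ we have $3\le r\le\log\log n+2$. For $1\le j<r$, let $\beta_j=4\cdot2^{2^{r-1-j}}$. Then
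\[
\beta_1\le\kappa_1d<\beta_1^2,\qquad \beta_{j+1}^2=4\beta_j\quad(j<r-1),\qquad \beta_{r-1}=8 .
\]
The degree bounds for decoding are $D_r=32$ and $D_j=\beta_jD_{j+1}$. This gives $D_1=4^{r-1}\beta_1^2$, so $d\le D_1\le(\kappa_1d)^4$. Finally, set
\[
\Lambda=\Lambda(r,g),\qquad \eta=\frac1{10r\Lambda^2},\qquad M=(\Lambda/\eta)^{c_1},
\]
and let $q$ be the least prime with
\begin{equation}\label{eq:q}
q\ge(D_1\Lambda/\eta)^{c_1}\qquad\text{and}\qquad q\ge4\Lambda M^2\kappa_1D_1/\eta .
\end{equation}
Thus $q=(g|H|\log n)^{O(1)}$.

\paragraph{Coins and Queries.}
The verifier chooses the following uniformly and independently:
\begin{itemize}
\item a point $\pi_1\in\F^{m_1+1}$, which is ignored and serves only to ensure (V3);
\item points $t_0\in\F^\mu$ and $x_r\in\F^4$;
\item for $1\le j<r$, points $y_j,y'_j\in\F^{m_j}$ and a pair $t_j=(u_j,\lambda_j)\in(\F\setminus\{1,\ldots,\kappa_j\})\times\F$.
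\end{itemize}
These choices are grouped as $\pi_{j+1}=(t_{j-1},y_j,y_j')$ for $1\le j<r$, and $\pi_{r+1}=(t_{r-1},x_r)$.

Define $\iota_j(u,\lambda)=(u,u^{\beta_j},\lambda,\lambda^{\beta_j})$. The tuple $z_j$ of \emph{checkpoints} of round $j$ is given by $z_1=z(t_0)$ and, for $1\le j<r$, by the single point $z_{j+1}=\iota_j(t_j)$. For a tuple $v$ of $\kappa$ scalars or vectors, let $I[v](u)$ be the polynomial of degree less than $\kappa$ whose values at $u=1,\ldots,\kappa$ are the entries of $v$. For $1\le j<r$, let
\[
Z_j(u)=\prod_{i=1}^{\kappa_j}(u-i),\qquad
\gamma_j(u,\lambda)=I[z_j](u)+Z_j(u)\,(y_j+\lambda y'_j),\qquad x_j=\gamma_j(t_j).
\]
So $\gamma_j$ is a surface through the checkpoints, and it is determined by $\pi_{j+1}$. The query sets are $X_j=\F^{m_j}$.

Property (V1) holds because $t_j$ is part of $\pi_{j+2}$. For $j<r$, fix all coins except $y_j$. Then $x_j$ is uniform, since $Z_j(u_j)\ne0$. The last query $x_r$ is a fresh coin. Hence, for every $j$,
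\begin{equation}\label{eq:indep}
\text{$\omega_j$, $t_{j-1}$ and $x_j$ are uniform and mutually independent.}
\end{equation}
As $x_{j-1}$ is a function of $(\omega_j,t_{j-1})$, this gives (V2). Property (V3) is clear for $j=1$, and $|\Pi_j|\ge q^8$ for $2\le j\le r$.

\paragraph{Answers and Acceptance.}
The answers have the form
\[
a_1=\theta_1,\qquad a_j=(v_{j-1},\theta_j)\quad(1<j<r),\qquad a_r=(v_{r-1},F^*).
\]
Here $\theta_j\in\F$ is the alleged value of $F_j$ at $x_j$, the tuple $v_j\in\F^{\kappa_j}$ holds its alleged values on $z_j$, and $F^*$ is a polynomial in four variables of degree at most $32$. Put $v_r=F^*(z_r)$. The transcript is accepted if $\Psi_{t_0}(v_1)$ holds and
\begin{equation}\label{eq:check}
\theta_j=I[v_j](u_j)+Z_j(u_j)\,v_{j+1}\qquad\text{for all }1\le j<r.
\end{equation}

A transcript consists of $O(m+r)=O(m)$ field elements. Since $|H|^m\le2^mn$, both $2^r|\vset|$ and the time to list the accepted transcripts are $q^{O(m)}=(n\cdot g^{\log\log n})^{O(1)}$. Also $|X_j|\ge q\ge\Lambda$ and $|\Omega|\ge q^m\ge\max\{n,g\}$.

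\paragraph{Yes-Instance Analysis.}
Suppose $\varphi$ is satisfiable, and let $F_1$ be the polynomial from Lemma~\ref{lem:arith}. Assume that for some $j<r$ we have a polynomial $F_j$ that depends only on $\omega_j$ and satisfies $\kappa_j\deg F_j<\beta_j^2$. This is true for $j=1$.

Let $v_j=F_j(z_j)$, applied entrywise. The polynomial $F_j\circ\gamma_j-I[v_j]$ vanishes identically in $\lambda$ for each $u\in\{1,\ldots,\kappa_j\}$. So it equals $Z_j(u)P(u,\lambda)$, where $P$ has degree less than $\beta_j^2$ in each variable. Writing the exponents of $P$ in base $\beta_j$, we get $P=F_{j+1}\circ\iota_j$ for a polynomial $F_{j+1}$ of degree less than $4\beta_j$. This bound equals $\beta_{j+1}^2$ if $j+1<r$, and $32$ if $j+1=r$. Both $v_j$ and $F_{j+1}$ depend only on $\omega_{j+1}$, so the induction continues.

The strategy answers with these tuples $v_j$, with $\theta_j=F_j(x_j)$, and with $F^*=F_r$. Then $\Psi_{t_0}(v_1)$ holds, and evaluating $F_j\circ\gamma_j=I[v_j]+Z_j\cdot(F_{j+1}\circ\iota_j)$ at $t_j$ gives~\eqref{eq:check}. So the strategy is perfect.

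\paragraph{No-Instance Analysis.}
Suppose $\varphi$ is unsatisfiable and a $\Lambda$-pseudo-strategy exists. For $j<r$ and $W\in\wset_j$, let $\Theta_W(x)$ be the set of values $\theta_j$ that occur in $L(W,x)$. Apply Lemma~\ref{lem:list} to $\Theta_W$ with degree $D_j$. This gives a set $\fset_W$ of at most $M$ polynomials.

Consider $e\in S$ and its transcript. For $j<r$, let $W\in\wset_j$ be the class of $e$. We call $e$ \emph{$j$-explained} if some $F\in\fset_W$ has $F(x_j)=\theta_j$ and $F(z_j)=v_j$. Every $e$ is considered $r$-explained, by its own polynomial $F^*$.

\begin{claim}\label{claim:first}
At most $\Lambda\eta|S|$ elements are $1$-explained.
\end{claim}
\begin{proof}
For $W\in\wset_1$, let $\event_W$ be the event that some member of $\fset_W$ passes at $t_0$. By Lemma~\ref{lem:arith} and~\eqref{eq:q}, its probability given $\omega_1$ is at most $4MD_1/q\le\eta$. It contains $\omega(e)$ for each $1$-explained $e\in W$. Now apply (P3).
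\end{proof}

\begin{claim}\label{claim:step}
For each $j<r$, at most $5\Lambda^2\eta|S|$ elements are $(j+1)$-explained but not $j$-explained.
\end{claim}
\begin{proof}
Write $\ell(\lambda)=\gamma_j(u_j,\lambda)$. For $W\in\wset_j$, let $\event_W$ be the event that $\ell$ is constant or is an exceptional line for $\Theta_W$ and $\fset_W$. Given $\omega_j$, the two coefficients of $\ell$ are independent and uniform in $\F^{m_j}$. So $\event_W$ has conditional probability at most $1/q+\eta\le2\eta$.

Next fix $W'\in\wset_{j+1}$, and let $W\in\wset_j$ contain it. The prefix $\omega(W')$ determines $\gamma_j$. If $j+1<r$, call $x\in X_{j+1}$ \emph{ambiguous} when two distinct members of $\fset_{W'}$ agree at $x$. If $j+1=r$, no point is ambiguous. For ambiguous $x$ let $\cset(x)=\emptyset$. For other $x$, let $\cset(x)$ consist of the polynomials
\[
\Gamma(u,\lambda)=I[v](u)+Z_j(u)\,F'(\iota_j(u,\lambda)),
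\]
where $(v,F')$ ranges over the following pairs. If $j+1=r$, they are the members of $L(W',x)$. Otherwise, they are the pairs with $F'\in\fset_{W'}$ and $(v,F'(x))\in L(W',x)$. Each answer in $L(W',x)$ gives at most one pair, so $|\cset(x)|\le\Lambda$. Each $\Gamma$ has degree at most $D_j$ in $\lambda$, and total degree at most $D_j+\kappa_j$.

Let $\event_{W'}$ be the union of the three events below. We bound their probabilities given $\omega_{j+1}=\omega(W')$. By~\eqref{eq:indep}, the variables $x_{j+1},u_j,\lambda_j$ are then independent and uniform.
\begin{enumerate}
\item[(i)] The point $x_{j+1}$ is ambiguous. The probability is at most $M^2D_1/q\le\eta$.
\item[(ii)] For some $\Gamma\in\cset(x_{j+1})$, the set $\{\lambda\mid\Gamma(u_j,\lambda)\in\Theta_W(\ell(\lambda))\}$ has fewer than $\eta q$ members and contains $\lambda_j$. The probability is at most $\Lambda\eta$.
\item[(iii)] For some $\Gamma\in\cset(x_{j+1})$ and $F\in\fset_W$, the polynomials $\Gamma$ and $F\circ\gamma_j$ are distinct but agree at $t_j$. Both have degree at most $(\kappa_1+1)D_1$, so the probability is at most $\Lambda M(\kappa_1+1)D_1/(q-\kappa_1)\le\eta$.
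\end{enumerate}
Apply (P3) to $\wset_j$ and to $\wset_{j+1}$. At most $\Lambda(4+\Lambda)\eta|S|\le5\Lambda^2\eta|S|$ elements $e$ have $\omega(e)\in\event_W\cup\event_{W'}$, where $W$ and $W'$ are the classes of $e$.

Let $e$ be any other element, and suppose it is $(j+1)$-explained by $F'$. Since (i) fails, the polynomial $\Gamma$ built from $(v_j,F')$ lies in $\cset(x_{j+1})$. By~\eqref{eq:check}, $\Gamma(t_j)=\theta_j\in\Theta_W(x_j)$. Since (ii) fails, $\Gamma(u_j,\lambda)\in\Theta_W(\ell(\lambda))$ for at least $\eta q$ values of $\lambda$. As $\ell$ is a non-exceptional line, $\Gamma(u_j,\cdot)=F\circ\ell$ for some $F\in\fset_W$. In particular, $F(x_j)=\Gamma(t_j)=\theta_j$. Since (iii) fails, $\Gamma=F\circ\gamma_j$. Substituting $u=1,\ldots,\kappa_j$ gives $F(z_j)=v_j$. So $e$ is $j$-explained.
\end{proof}

Every element is $r$-explained, so it is counted by Claim~\ref{claim:first} or, for some $j$, by Claim~\ref{claim:step}. Hence $|S|\le5r\Lambda^2\eta|S|=|S|/2$, a contradiction. This proves Theorem~\ref{thm:protocol}.

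\section{The Routing Construction}\label{sec:construction}

We now build the instance of Theorem~\ref{thm:routing} from an arbitrary $r$-round protocol $\vset$. Identify each of the sets $\Pi_j,X_j,A_j$ with an initial segment of the non-negative integers.

\paragraph{Parameters.}
For $1\le j\le r$, let $R_j=|A_j|^2|X_j|$. The answer $a$ to the query $x$ is encoded by the \emph{shift}
\[
\sigma_j(x,a)=a\cdot(|A_j|\,x+1)\in[R_j].
\]
The factor that depends on $x$ acts like the key of an authentication code. It stops the endpoint that does not hold the query from producing the displacement.

\begin{observation}\label{obs:key}
For each integer $\Delta\ne0$, at most one $x\in X_j$ admits $a,a'\in A_j$ with $\sigma_j(x,a)-\sigma_j(x,a')=\Delta$.
\end{observation}
\begin{proof}
We have $|\Delta|=|a-a'|(|A_j|x+1)$ with $0<|a-a'|<|A_j|$. So $|a-a'|$ is the remainder of $|\Delta|$ modulo $|A_j|$, and this determines $x$.
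\end{proof}

The scales of the construction are $s_r=4|\Pi_{r+1}|$ and, for $j=r,\ldots,1$,
\[
w_j=2R_js_j,\qquad s_{j-1}=|\Pi_j|\,w_j .
\]
Let $T_j=\prod_{i=j+1}^{r+1}|\Pi_i|$ be the number of extensions of a prefix $\omega_j$, and let $k_j=s_j/4=T_j\prod_{i=j+1}^r2R_i$. We set $Q=4s_0$ and $K=|\Omega|\prod_jR_j$. Note that $k_0=2^rK$ and $|\Omega|\le Q\le16\cdot2^r|\vset|^2$.

\paragraph{Sites.}
Sources are placed on \emph{side $0$} and destinations on \emph{side $1$}. Side $b$ handles the rounds in $J_b=\{1\le j\le r\mid j\equiv b\pmod2\}$. For $\omega\in\Omega$, a vector $\alpha\in\prod_j[2R_j]$ of \emph{offsets}, and a tuple $\mathbf x\in\prod_{j\in J_b}X_j$, define
\[
\col(\omega,\alpha)=1+4\pi_{r+1}+\sum_{j=1}^r(\pi_jw_j+\alpha_js_j),\qquad
\row_b(\mathbf x)=1+2bs_0+\sum_{j\in J_b}2x_jw_j .
\]
Thus $(\col(\omega,\alpha)-1)/4$ is the mixed-radix number with digits $\pi_1,\alpha_1,\ldots,\pi_r,\alpha_r,\pi_{r+1}$. For $0\le j\le r$, downward induction on $j$ gives
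\begin{equation}\label{eq:tails}
1+4\pi_{r+1}+\sum_{i=j+1}^r(\pi_iw_i+\alpha_is_i)\le s_j-3,\qquad
1+\sum_{i\in J_b,\ i>j}2x_iw_i<s_j .
\end{equation}
The second bound uses $2x_i\le|\Pi_i|-2$, which follows from (V3).

Let $\site_b(\omega,\alpha)$ be the vertex in column $\col(\omega,\alpha)$ and row $\row_b((x_j(\omega))_{j\in J_b})$. Each side has $k_0$ sites, all in distinct columns. No site is in the first or last row, so every site is a vertex of the wall.

\paragraph{Demand Pairs.}
For every accepted transcript $(\omega,a)$ and every $\tau\in\prod_j[R_j]$, the set $\mset$ contains the pair
\[
\big(\site_0(\omega,\alpha^0),\ \site_1(\omega,\alpha^1)\big),\qquad\text{where}\quad
\alpha^b_j=\begin{cases}\tau_j+\sigma_j(x_j(\omega),a_j)&\text{if }j\in J_b,\\ \tau_j&\text{otherwise.}\end{cases}
\]
The pair determines $\omega$, $\tau$ and $a$. The whole instance can be written down in time $\poly(2^r|\vset|)$.

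\paragraph{Cells.}
For $1\le j\le r$, partition the grid into squares of size $s_j\times s_j$. A square that contains a site is a \emph{level-$j$ cell}. Since $s_{j+1}$ divides $s_j$, each level-$(j+1)$ cell lies in a level-$j$ cell. By~\eqref{eq:tails}, the sites of a cell all belong to one side $b$. We call the cell \emph{active} if $j\in J_b$, and \emph{passive} otherwise. Each demand pair has one terminal in an active level-$j$ cell and one in a passive level-$j$ cell.

\begin{observation}\label{obs:cells}
The sites of a level-$j$ cell have the same $\omega_j$ and the same $\alpha_j$. In addition:
\begin{itemize}
\item An active cell has exactly $k_j/|X_j|$ sites. They share the query $x_j$, which we call the query of the cell. At most $k_j/T_j$ of them have any given $\omega$.
\item In a passive cell, each $x\in X_j$ is the $j$th query of exactly a $1/|X_j|$ fraction of the sites.
\end{itemize}
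\end{observation}
\begin{proof}
By~\eqref{eq:tails}, two sites of side $b$ share a level-$j$ cell exactly when they agree on $\omega_j$, on $\alpha_1,\ldots,\alpha_j$, and on the queries $x_i$ with $i\in J_b$ and $i\le j$. By (V1), the queries with $i\le j-2$ are determined by $\omega_j$. So an active cell is specified by $(\omega_j,\alpha_1,\ldots,\alpha_j,x_j)$, and a passive cell by $(\omega_j,\alpha_1,\ldots,\alpha_j,x_{j-1})$. The remaining offsets can be chosen freely, in $k_j/T_j$ ways. Both items now follow from (V2).
\end{proof}

\section{Yes-Instance Analysis}\label{sec:yes}

Let $f_1,\ldots,f_r$ be a perfect strategy. We route one demand pair for each $(\omega,\tau)\in\Omega\times\prod_j[R_j]$, namely the one with answers $a_j=f_j(\omega_j,x_j(\omega))$. There are $K$ such pairs. We first define a \emph{track} for each of them, which assigns a column $p_{\omega,\tau}(y)$ to each relevant row $y$. We then turn the tracks into paths.

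Call a row \emph{marked} if it equals $\row_b(\mathbf x)$ for some $b$ and some $\mathbf x\in\prod_{j\in J_b}X_j$. By~\eqref{eq:tails}, the row determines $b$ and $\mathbf x$. For such a row $y$, let $p_{\omega,\tau}(y)=\col(\omega,\alpha)$, where
\[
\alpha_j=\begin{cases}\tau_j+\sigma_j(x_j,f_j(\omega_j,x_j))&\text{if }j\in J_b,\\ \tau_j&\text{otherwise.}\end{cases}
\]
Here $x_j$ is the entry of $\mathbf x$, which need not equal $x_j(\omega)$. The track of $(\omega,\tau)$ passes through both terminals of its demand pair.

\begin{claim}\label{claim:order}
The tracks appear in the same left-to-right order in all marked rows, at distance at least $4$ from each other.
\end{claim}
\begin{proof}
In a fixed marked row, $\alpha_j-\tau_j$ depends only on $\omega_j$. Take two tracks, and consider the first position at which their sequences $(\pi_1,\tau_1,\ldots,\pi_r,\tau_r,\pi_{r+1})$ differ. Their digit sequences $(\pi_1,\alpha_1,\ldots,\pi_r,\alpha_r,\pi_{r+1})$ first differ at the same position, and in the same direction. So their order does not depend on the row. All the columns are congruent to $1$ modulo $4$.
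\end{proof}

\begin{claim}\label{claim:slope}
For every track $p$ and all marked rows $y,y'$, we have $|p(y)-p(y')|\le|y-y'|$.
\end{claim}
\begin{proof}
If the rows belong to different sides, then $|y-y'|>s_0>|p(y)-p(y')|$ by~\eqref{eq:tails}. Otherwise, assume $y\neq y'$, and let $j$ be the first index at which their tuples differ. Then $|y-y'|>2w_j-s_j\ge w_j$. The two columns have the same digits $\pi_1,\alpha_1,\ldots,\alpha_{j-1},\pi_j$, so they differ by less than $w_j$.
\end{proof}

Extend each track between consecutive marked rows by interpolating linearly and rounding down. By Claim~\ref{claim:order}, distinct tracks are still at distance at least $4$ in every row. By Claim~\ref{claim:slope}, $|p(y+1)-p(y)|\le1$. Also $1\le p(y)\le s_0-3$.

The path for a track $p$ starts at its source and descends to its destination. To move from row $y$ to row $y+1$, it uses the column $c\in\{p(y),p(y)+1\}$ for which $y+c$ is even. This edge belongs to the wall. Within each row, the path moves horizontally from the column where it arrives to the column where it leaves or ends. In row $y$ it therefore uses only columns from $p(y)-1$ to $p(y)+2$. These ranges are disjoint for distinct tracks, so the $K$ paths are node-disjoint. This proves the first item of Theorem~\ref{thm:routing}.

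\section{No-Instance Analysis}\label{sec:no}

It remains to prove the second item of Theorem~\ref{thm:routing}. Let $S_0\subseteq\mset$ be routed by node-disjoint paths in $G^Q$, with $|S_0|\ge K/g$. Put
\[
h=8r2^rg,\qquad B=4\cdot10^4h^4,\qquad \Lambda=\Lambda(r,g)=(16h)^8\ge2B^2 .
\]
Each site is a terminal of at most one pair of $S_0$, so $8rk_0/h\le|S_0|\le k_0$. For each level we discard four sets of at most $k_0/h$ pairs each. The remaining set $S$ then satisfies
\begin{equation}\label{eq:S}
|S|\ge4rk_0/h\ge k_0/h,
\end{equation}
and we show that it forms a $\Lambda$-pseudo-strategy.

\paragraph{Splitting the Routing into Classes.}
Call two pairs \emph{$j$-adjacent} if some level-$j$ cell contains a terminal of each. The \emph{$j$-components} of a set of pairs are its connected components under this relation. The next lemma is the only place where we use planarity.

\begin{lemma}\label{lem:split}
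For each $j$, one can discard at most $|S_0|/h$ pairs from $S_0$, so that each $j$-component of the remaining set has at most $10^4h^2s_j$ pairs.
\end{lemma}
\begin{proof}
Write $s=s_j$. If a terminal lies in the $i$th column of its level-$j$ cell, let its \emph{cross} be the union of the $i$th column and the $i$th row of that cell. Any two crosses in a cell intersect. The terminals in a cell lie in distinct columns, so each vertex lies on at most two crosses. The \emph{region} of a pair in $S_0$ is the union of its path and its two crosses. Regions are connected, and each vertex lies in at most three of them.

Let $U\subseteq S_0$ be non-empty, and consider the planar graph formed by the regions of $U$. A vertex of this graph that lies on none of their crosses is an inner vertex of a path and has degree $2$. Suppress all such vertices, which leaves at most $4s|U|$ vertices. Give weight $1/|U|$ to each source of $U$, and apply Theorem~\ref{thm:LT}. Discard the pairs whose regions meet $C$. There are at most $3\sqrt{32s|U|}<17\sqrt{s|U|}$ of them. Every other region lies within $V_1$ or within $V_2$, and the regions of $j$-adjacent pairs intersect. So the rest of $U$ splits into two sets of size at most $2|U|/3$, with no $j$-adjacency between them.

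Starting from $S_0$, repeat this step on every set of size greater than $p_0=10^4h^2s$. When $U$ is split, charge $17\sqrt{s/|U|}$ to each of its members. This pays for the discarded pairs. The sets that contain a given pair shrink geometrically, so its total charge is at most
\[
17\sqrt{s/p_0}\,\sum_{i\ge0}(2/3)^{i/2}<100\sqrt{s/p_0}=1/h.\qedhere
\]
\end{proof}

Apply the lemma for every $j$, and let $S_1$ be the set of pairs that are never discarded. The \emph{level-$j$ classes} are the $j$-components of $S_1$. Each has at most $4\cdot10^4h^2k_j$ pairs. Since cells are nested, the level-$(j+1)$ classes refine the level-$j$ classes. By Observation~\ref{obs:cells}, all pairs in a level-$j$ class have the same $\omega_j$. All pairs of $S_1$ with a terminal in a given level-$j$ cell belong to one class, and we say that this class \emph{owns} the cell.

\paragraph{Pruning the Classes.}
For each $j$ separately, we start from $S_1$ and perform three steps. Cells and classes below are of level $j$, and the query of a pair is its query $x_j$.

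\begin{enumerate}
\item An active cell is \emph{heavy} if at least a $1/h$ fraction of its sites are terminals of $S_1$. Discard the pairs whose active cell is not heavy. There are at most $k_0/h$ of them. A heavy cell contains at least $k_j/(h|X_j|)$ terminals of its owner, so
\begin{equation}\label{eq:heavy}
\text{each class owns at most $4\cdot10^4h^3|X_j|=B|X_j|/h$ heavy cells.}
\end{equation}

\item A query $x$ is \emph{crowded} for a class $W$ if $W$ owns more than $B$ heavy cells with query $x$. By~\eqref{eq:heavy}, at most $|X_j|/h$ queries are crowded for $W$. Discard each pair whose query is crowded for its class. A passive cell has at most one owner, so by Observation~\ref{obs:cells} the discarded pairs occupy at most a $1/h$ fraction of its sites. Hence at most $k_0/h$ pairs are discarded.

\item For a class $W$ and $t\in[R_j]$, let $X(W,t)$ be the set of queries of the pairs in $W$ that survived steps 1 and 2 and have $\tau_j=t$. Call $t$ \emph{popular} for $W$ if $|X(W,t)|\ge|X_j|/h$. Discard each remaining pair whose $\tau_j$ is not popular for its class. A passive cell determines both $W$ and $t$, because $\tau_j$ is the $j$th offset of the passive terminal. So the discarded pairs again occupy at most a $1/h$ fraction of the sites of each passive cell, and there are at most $k_0/h$ of them.
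\end{enumerate}

\begin{claim}\label{claim:popular}
Each class has fewer than $2B$ popular values.
\end{claim}
\begin{proof}
Fix a class $W$ and a popular value $t$. For each $x\in X(W,t)$, choose one pair that witnesses this membership, and take its active cell. This gives a set $Y(t)$ of at least $|X_j|/h$ heavy cells owned by $W$, with distinct queries.

Suppose $t\ne t'$ are popular and a cell with query $x$ lies in $Y(t)\cap Y(t')$. Its $j$th offset equals both $t+\sigma_j(x,a)$ and $t'+\sigma_j(x,a')$, for some answers $a,a'$. By Observation~\ref{obs:key}, the difference $t'-t$ determines $x$. Hence $|Y(t)\cap Y(t')|\le1$.

If there were $2B$ popular values, their sets would together contain more than $2B|X_j|/h-2B^2$ cells. Since $|X_j|\ge\Lambda\ge2Bh$, this quantity is at least $B|X_j|/h$, contradicting~\eqref{eq:heavy}.
\end{proof}

\paragraph{The Pseudo-Strategy.}
Let $S$ consist of the pairs of $S_1$ that survive the pruning at all levels, so that~\eqref{eq:S} holds. Each pair carries the accepted transcript that defined it. Let $\wset_j$ consist of the non-empty sets $W\cap S$, where $W$ is a level-$j$ class. We have already verified the refinement condition and (P1).

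For (P2), fix $W$ and $x$, and consider a pair in $W\cap S$ with query $x$. By steps 1 and 2, its active cell is one of at most $B$ cells, and this cell determines $\tau_j+\sigma_j(x,a_j)$. By step 3 and Claim~\ref{claim:popular}, there are fewer than $2B$ possible values of $\tau_j$. Since $\sigma_j(x,\cdot)$ is injective, there are at most $2B^2\le\Lambda$ possible answers $a_j$.

For (P3), we first count the classes. If $W\cap S\ne\emptyset$, then $W$ has a popular value, so it owns at least $|X_j|/h$ active cells. There are $k_0|X_j|/k_j$ active cells in total. Therefore $|\wset_j|\le hk_0/k_j$.

Next, fix $W$ and $\omega$. The pairs of $W\cap S$ with coins $\omega$ have their active terminals in at most $B$ cells. By Observation~\ref{obs:cells}, there are at most $Bk_j/T_j$ such pairs. An event of conditional probability at most $\eta$ contains at most $\eta T_j$ extensions of the prefix of $W$. So the sum in (P3) is at most
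\[
\frac{hk_0}{k_j}\cdot\eta T_j\cdot\frac{Bk_j}{T_j}=\eta Bhk_0\le\eta Bh^2|S|\le\Lambda\eta|S|,
\]
where we used~\eqref{eq:S}. This completes the proof of Theorem~\ref{thm:routing}.

\appendix
\section*{Appendix}

\section{Proofs Omitted from Section~\ref{sec:protocol}}\label{app:omitted}

\subsection{Proof of Lemma~\ref{lem:arith}}

We use the usual arithmetization, with the vanishing certificate of Ben-Sasson and Sudan~\cite{BS}. Name the variables of $\varphi$ by distinct points of $H^m$. Write $\xi=(\xi_1,\ldots,\xi_\mu)$ as $(\xi^1,\xi^2,\xi^3,b_1,b_2,b_3)$, with $\xi^i\in\F^m$. A clause corresponds to a point $\xi\in H^\mu$ in which $\xi^i$ names its $i$th variable and $b_i\in\{0,1\}$ is the value that satisfies its $i$th literal. Let $\Phi$ be the polynomial of degree less than $|H|$ in each variable that equals $1$ at these points and $0$ elsewhere on $H^\mu$. Let $Z_H(u)=\prod_{a\in H}(u-a)$.

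The tuple $z(\xi)$ consists of the points $(0,\xi^i,0,\ldots,0)$ for $i=1,2,3$, followed by the points $(l,\xi)$ for $l=1,\ldots,\mu$. The predicate $\Psi_\xi(\nu_1,\ldots,\nu_{\mu+3})$ is the equation
\begin{equation}\label{eq:psi}
\Phi(\xi)\prod_{i=1}^3(\nu_i-b_i)=\sum_{l=1}^\mu Z_H(\xi_l)\,\nu_{3+l}.
\end{equation}
Since $|H|^\mu=n^{O(1)}$, these can be computed in the stated time.

Suppose $\varphi$ is satisfiable, and extend a satisfying assignment to a polynomial $\hat A$ on $\F^m$ of degree at most $m|H|$. The polynomial $\Phi(\xi)\prod_i(\hat A(\xi^i)-b_i)$ has degree at most $2\mu|H|$ and vanishes on $H^\mu$. Divide it successively by $Z_H(\xi_1),\ldots,Z_H(\xi_\mu)$. The remainder has degree less than $|H|$ in each variable and vanishes on $H^\mu$, so it is zero. Hence the polynomial equals $\sum_lZ_H(\xi_l)U_l(\xi)$, where $\deg U_l\le2\mu|H|$. Interpolation in the first variable gives a polynomial $F$ with $F(0,\xi)=\hat A(\xi^1)$ and $F(l,\xi)=U_l(\xi)$ for $1\le l\le\mu$. It has degree at most $2\mu|H|+\mu\le d$, and it passes at every $\xi$.

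Now suppose $\varphi$ is unsatisfiable, and let $\deg F\le D$. Substitute the values of $F$ into~\eqref{eq:psi}. The difference of the two sides is a polynomial in $\xi$ of degree at most $4D$. Assign $1$ to the variable named $x$ if $F(0,x,0,\ldots,0)=1$, and assign $0$ otherwise. Some clause is violated. At the corresponding point $\xi$, the left side of~\eqref{eq:psi} is non-zero and the right side is zero. So the difference is a non-zero polynomial, and it vanishes on at most a $4D/q$ fraction of $\F^\mu$. \qed

\subsection{Proof of Lemma~\ref{lem:list}}

This is the standard passage from agreement to list decoding (see~\cite{AS03}), adapted to tables of lists. Let $\epsilon=\eta^2/(2\Lambda)$, $\rho=\epsilon^{c_0}/2$ and $M_0=\lceil(\Lambda+1)/\rho\rceil$. If $c_1$ is a large enough constant, then $M_0\le(\Lambda/\eta)^{c_1}$, and $q$ exceeds each of $M_0^2D$, $2M_0D/\eta$, $(D+1)/\rho$ and $(D/\epsilon)^{c_0}$.

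Let $\fset$ contain every polynomial $F$ of degree at most $D$ with $F(x)\in\Theta(x)$ for at least a $\rho$ fraction of the points $x$. Two such polynomials agree on at most a $D/q$ fraction of the points. By inclusion--exclusion, the graphs of $M_0$ of them would cover at least $(M_0\rho-M_0^2D/q)q^k>\Lambda q^k$ pairs $(x,\theta)$ with $\theta\in\Theta(x)$. This is impossible, so $|\fset|<M_0$.

Let $\Theta'(x)=\Theta(x)\setminus\{F(x)\mid F\in\fset\}$, and suppose that more than an $\eta$ fraction of the lines are exceptional. For an exceptional line $\ell$, let $p_\ell$ be a witness, and for other lines let $p_\ell=0$. A witness agrees with each $F\circ\ell$ on at most $D$ points. So $p_\ell(\lambda)\in\Theta'(\ell(\lambda))$ for at least $\eta q-M_0D\ge\eta q/2$ values of $\lambda$.

Choose $f(x)$ uniformly from $\Theta'(x)$ when this set is non-empty. Otherwise let $f(x)$ be the $(D+1)$st power of the first coordinate of $x$. The expected value of $\Pr_{\ell,\lambda}[f(\ell(\lambda))=p_\ell(\lambda)]$ is at least $\epsilon$, so some choice of $f$ achieves this value. By Theorem~\ref{thm:LDT}, a polynomial $F$ of degree at most $D$ agrees with $f$ on at least a $2\rho$ fraction of the points. It agrees with the $(D+1)$st power of a coordinate on at most a $(D+1)/q\le\rho$ fraction. Hence $F(x)\in\Theta'(x)$ for at least a $\rho$ fraction of the points. But then $F\in\fset$, which contradicts the definition of $\Theta'$. \qed

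\section{From \NDP{} to \EDP{} in Walls}\label{app:edp}

The following observation is folklore. We need it because different demand pairs of $\mset$ may share a terminal.

\begin{observation}\label{obs:edp}
In a graph of maximum degree $3$, any $p$ edge-disjoint paths, each with at least one edge, include at least $p/9$ node-disjoint paths.
\end{observation}
\begin{proof}
A vertex common to two of the paths is an endpoint of one of them, and each vertex lies on at most three paths. So at most $4p$ pairs of paths intersect. The intersection graph has average degree at most $8$, and therefore has an independent set of size at least $p/9$.
\end{proof}

\section{Polynomial Hardness from Two-Variable Constraints}\label{app:csp}

The loss of $\log\log N$ in Theorem~\ref{thm:main} comes from the number of rounds. It disappears under the hypothesis below. This is the polynomial-error case of the Projection Games Conjecture~\cite{Mos} on biregular graphs, without the requirements of projection constraints and near-linear size.

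A \emph{biregular 2-CSP} consists of a biregular bipartite graph $(U,V,E)$ without isolated vertices, an alphabet $\Sigma$, and a set of compatible label pairs for each edge. Its size is $|E||\Sigma|^2$. Its value is the largest fraction of edges that receive compatible labels under a labeling of $U\cup V$.

\begin{theorem}
Suppose that for some $\delta>0$ it is $\NP$-hard to distinguish biregular 2-CSPs of size $n$ and value $1$ from those of value at most $n^{-\delta}$. Then for some $c>0$, the three problems of Theorem~\ref{thm:main} are $\NP$-hard to approximate within $N^c$.
\end{theorem}
\begin{proof}
We may assume $\delta\le1$. Let $g=\lfloor n^{\delta/50}\rfloor$ and $\Lambda=\Lambda(2,g)$. We define a two-round protocol with $X_1=V\times[\Lambda]$, $X_2=[\Lambda]$ and $A_1=A_2=\Sigma$. The coin $\pi_1\in[2|X_1|]$ is ignored. The coin $\pi_2\in U\times[2\Lambda]$ selects a vertex $u$. The coin $\pi_3$ consists of the index of a neighbor $v$ of $u$ and two numbers $i_1,i_2\in[\Lambda]$. The queries are $x_1=(v,i_1)$ and $x_2=i_2$. The verifier accepts if the label $a_2$ for $u$ is compatible with the label $a_1$ for $v$. Properties (V1)--(V3) hold, the size is $n^{O(1)}$, and a labeling of value $1$ gives a perfect strategy.

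Suppose the value is at most $n^{-\delta}$ and a $\Lambda$-pseudo-strategy exists. For $W\in\wset_1$, let $p_W(u)$ be the maximum, over labels $a$, of the probability given $u$ that $a$ is compatible with some member of $L(W,x_1)$. Give each $u$ its best label. Give each $v$ a random member of $L(W,(v,i))$ for a random $i$, or any label if this list is empty. This labeling shows that $\mathbf E_u[p_W(u)]\le\Lambda n^{-\delta}$.

Let $\eta=\sqrt{\Lambda n^{-\delta}}$. By Markov's inequality and (P3), at most $\Lambda\eta|S|$ elements have $p_W(u)>\eta$, where $W\in\wset_1$ is the class of the element. Every other element lies in a class $W'\in\wset_2$, with $W'\subseteq W$, whose vertex $u$ has $p_W(u)\le\eta$. Given $\omega(W')$, the event that $L(W',x_2)$ and $L(W,x_1)$ contain compatible labels has probability at most $\Lambda\eta$. This event holds for all elements of $W'$. By (P3), there are at most $\Lambda^2\eta|S|$ such elements.

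Thus $1\le2\Lambda^2\eta$, so $n^\delta\le4\Lambda^5=O(n^{4\delta/5})$, which fails for large $n$. Theorem~\ref{thm:routing} and Observation~\ref{obs:edp} now give a gap of $g/9$ on instances with $N=n^{O(1)}$ vertices.
\end{proof}

\end{document}
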